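# Three-dimensional Alexandrov spaces are smoothable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact three-dimensional Alexandrov space of curvature $\ge\kappa$ that is homeomorphic to a manifold is a limit of smooth Riemannian 3-manifolds of sectional curvature $\ge\kappa$. This solves a problem from the late 1980s. It follows that every compact Alexandrov 3-space is a limit of Riemannian orbifolds with the same curvature bound, that the boundary conjecture holds for compact Alexandrov 3-spaces, and that most Alexandrov 3-manifolds have no singular points.

## 1. Introduction

Itoh, Rouyer and Vîlcu [IRV] proved that most Alexandrov surfaces, in the sense of Baire category, have no conical points. Their proof rests on a fact going back to Alexandrov: smooth surfaces of curvature $\ge\kappa$ are dense among Alexandrov surfaces of curvature $\ge\kappa$ [IRV, Lemma 2.4]. In dimensions $\ge5$ the corresponding statement is false even for topological manifolds, by Kapovitch [K1]. In dimension three, Lebedeva, Matveev, Petrunin and Shevchishin [LMPS, §2] record the following problem, which they date to the end of the 1980s.

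> Prove that any compact 3-dimensional Alexandrov space which is homeomorphic to a manifold admits approximation by 3-dimensional Riemannian manifolds with the same lower curvature bound.

They solved it for nonnegatively curved polyhedral manifolds, and Spindeler [Sp] solved it for another special class. Simon [S1, S2] and Simon–Topping [ST] constructed Ricci flows from three-dimensional spaces that are *assumed* to be limits of smooth manifolds; see Flower [Fl] for uniqueness results. We solve the problem in general.

**Theorem A.** *Let $(X,d)$ be a compact 3-dimensional Alexandrov space of curvature $\ge\kappa$, homeomorphic to a closed manifold. Let $G$ be a finite group of isometries of $X$. Then $X$ has a $G$-invariant smooth structure and $G$-invariant smooth metrics with $\sec\ge\kappa$ whose distance functions converge uniformly to $d$.*

**Theorem B.** *Under the same assumptions there is a $G$-invariant Ricci flow $g(t)$, $0<t\le T$, on $X$ such that $d_{g(t)}\to d$ uniformly as $t\to0$ and*
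$$|{\rm Rm}|\le C/t,\qquad \sec\ge\kappa-C\max(-\kappa,0)\,t\,(1+|{\rm scal}|).$$

**Corollary C.** *Let $X$ be any compact 3-dimensional Alexandrov space of curvature $\ge\kappa$.*

1. *$X$ is a Gromov–Hausdorff limit of Riemannian 3-orbifolds with $\sec\ge\kappa$.*
2. *Each component of $\partial X$, with its intrinsic metric, has curvature $\ge\kappa$.*

Part 2 is the compact three-dimensional case of the boundary conjecture of [BGP]. The conjecture was known for convex bodies in Riemannian manifolds [AKP], for leaf spaces [GMP], and recently for convex bodies in smoothable spaces [Le].

**Corollary D.** *In the Baire space of compact Alexandrov spaces of curvature $\ge\kappa$ that are closed 3-manifolds, a residual set of spaces have all their tangent cones isometric to $\mathbb R^3$.*

**Outline.** We smooth $X$ at a small scale. The errors must be small *relative to the amount of curvature nearby*, however tiny that amount is. To achieve this we linearize the Alexandrov condition (§3). Where $X$ is nearly flat it has, to first order, a curvature measure, which the heat equation smooths. Elsewhere we use Ricci flows of cones and products (§2). The two smoothings agree to first order (§4), so they can be glued (§5). The result satisfies a nonlocal pinching condition. Ricci flow converts this into the pointwise pinching used in [S1, CXZ, LMPS], up to a decaying error (§6). We then pass to the limit (§7) and recover the sharp bound for $\kappa<0$ (§8).

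**Conventions.** We scale so that $|\kappa|\le1$. We use freely the basic theory of Alexandrov spaces [BGP] and Perelman's stability theorem [K2]. The curvature operator $\mathcal R$ has eigenvalues $\lambda_1\le\lambda_2\le\lambda_3$, normalized to be sectional curvatures, and $S=\operatorname{tr}\mathcal R={\rm scal}/2$. The Euclidean metric is $\delta$, and $B_r\subset\mathbb R^3$ is the ball about $0$. We pass to subsequences without comment.

## 2. Model flows

Fix $v>0$ with $\mathcal H^3(B(x,r))\ge4vr^3$ for all $x\in X$ and all small $r$. A *model flow* is a complete 3-dimensional Ricci flow $(N,g(t))_{t>0}$ with $\sec\ge0$, bounded curvature on compact time intervals, and $\operatorname{vol}B_t(x,r)\ge2vr^3$ for all $x,r,t$.

A complete 3-manifold with bounded nonnegative curvature and this volume growth generates a model flow, and all model flows satisfy $|\mathcal R|\le A_0(v)/t$; see [Pe, §11] and [SS]. Complete flows of bounded curvature are determined by their initial metric [CZ]. On a model flow, $tS$ is nondecreasing [H2] and
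$$d_t\le d_\tau\le d_t+C_0\sqrt t\qquad(0<\tau\le t).\tag{2.1}$$
Thus $d_0=\lim_{t\to0}d_t$ is a nonnegatively curved Alexandrov metric on $N$. We call $(N,d_0)$ the *initial space*. Pointed model flows form a compact family, and their initial spaces converge when they do.

A *blow-up* of $X$ is a pointed limit of $(s_i^{-1}X,p_i)$ with $s_i\to0$. A *vertex* is a point whose tangent cone contains no line.

**Lemma 2.1.** *There are at most countably many vertices. A blow-up contains a line unless $d(p_i,x)=O(s_i)$ for a vertex $x$, in which case it is $T_xX$. Every blow-up is the initial space of a model flow. For $T_xX$, the flow can be chosen invariant under the stabilizer $G_x$.*

*Proof.* Let $p_i\to x$ with $p_i\ne x$. Convergence to the tangent cone gives points $q_i$ with $d(p_i,q_i)/d(p_i,x)\to1$ and comparison angles $\tilde\angle xp_iq_i\to\pi$. Hence, for each $\varepsilon>0$, only finitely many spaces of directions have diameter $\le\pi-\varepsilon$. Also, the blow-up contains a line if $d(p_i,x)/s_i\to\infty$.

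To construct the flows it suffices, by compactness, to approximate a blow-up by smooth manifolds with bounded nonnegative curvature and the required volume growth. The boundary of a convex set in $\mathbb R^4$, possibly degenerate, is approximated by level sets of its mollified distance function. These have bounded curvature, the same asymptotic cone and the same symmetries. A split blow-up is $\mathbb R\times P$, where $P$ is a nonnegatively curved plane. So it is such a boundary, by Alexandrov's embedding theorem [Al].

For $T_xX$, write the space of directions as $(S^2,e^{2w}g_{S^2})$, where $1-\Delta w\ge e^{2w}$ weakly and $G_x$ acts orthogonally [Re, Ri]. Applying the heat semigroup to $w$ preserves this inequality, by Jensen's inequality. After slight rescaling we obtain invariant smooth metrics of curvature $>1$, which converge by Reshetnyak's theorem [Re]. Each embeds as a convex surface in $S^3$, uniquely up to congruence [Po, dCW]. Its cone is therefore the boundary of an invariant convex set in $\mathbb R^4$. ∎

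**Lemma 2.2.** *If the initial spaces of two model flows contain lines, every isometry between the initial spaces is an isometry of the flows.*

*Proof.* By (2.1) and triangle comparison, each time slice contains a line. Hence each flow is either flat $\mathbb R^3$, or $\mathbb R\times(P,g_P(t))$ with $P$ a positively curved plane. In the second case $(P,d_0)$ contains no line, so the isometry respects the splittings.

We now argue as in [Ri]. Write $g_P(t)=e^{2w_t}|dz|^2$. As $t\downarrow0$, the superharmonic functions $w_t$ increase to a superharmonic function $w_0$. The total curvatures stay uniformly below $2\pi$, by the volume growth. By Reshetnyak's convergence theorem, $d_0$ is the metric $e^{w_0}|dz|$. Isometries between such metrics are conformal or anticonformal [Re]. We thus have two complete conformal flows on one Riemann surface, whose area measures tend weakly to the same nonatomic measure $\mathcal H^2_{d_0}$. By Topping–Yin [TY], two such flows coincide. ∎

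## 3. Linearizing the Alexandrov condition

For a point $q$ of an Alexandrov 3-space, let $\omega(q)$ be the pointed Gromov–Hausdorff distance from $\bar B(q,1)$ to the Euclidean unit ball. Put
$$\omega^*(p)=\max_q e^{-2d(p,q)}\omega(q).$$
We call $(Y_i,p_i,m_i)$ an *almost flat sequence* if $Y_i$ has curvature $\ge\kappa_i$, $(Y_i,p_i)\to(\mathbb R^3,0)$, and
$$0<m_i\to0,\qquad \omega^*(p_i)=O(m_i),\qquad \kappa_i/m_i\to\bar\kappa\in\mathbb R .$$

Choose $a_i^0,\dots,a_i^3\in Y_i$ converging to affinely independent points. Choose $\bar a_i^j\in\mathbb R^3$ with the same limits and, up to $O(m_i)$, the same mutual distances. The *distance chart* $u_i:Y_i\to\mathbb R^3$ is defined by the linear system
$$|u_i(y)-\bar a_i^j|^2-|u_i(y)-\bar a_i^0|^2=d^2(y,a_i^j)-d^2(y,a_i^0),\qquad j=1,2,3.\tag{3.1}$$
It is *standard* if the limits are $0,e_1,e_2,e_3$ and the mutual distances agree exactly.

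For a symmetric 2-tensor $k$ and a vector field $\xi$ on $\mathbb R^3$, put
$$D_k(x,y)=\tfrac12\int_{[x,y]}k(e,e),\qquad D_\xi(x,y)=\langle\xi(y)-\xi(x),e\rangle,\qquad e=\frac{y-x}{|y-x|}.$$
These are the first variations of distance under $\delta+\varepsilon k$ and ${\rm id}+\varepsilon\xi$. For smooth $\xi$ we have $D_\xi=D_{\mathcal L_\xi\delta}$. Write $\mathcal R'(k)$ and ${\rm Ric}'(k)$ for the linearized curvatures at $\delta$. For a mollifier $\rho\ge0$, put $(D*\rho)(x,y)=\int D(x-z,y-z)\rho(z)\,dz$.

**Proposition 3.1.** *For every $r$ and all large $i$, $u_i$ maps $B(p_i,r+1)$ homeomorphically onto an open set containing $B_r$. In these coordinates*
$$D_i(x,y)=\frac{d(x,y)-|x-y|}{m_i}$$
*subconverges locally uniformly to a continuous function $D$ with the following properties.*

*(a) On $B_r\times B_r$, $r\ge1$, we have $|D|\le e^{Cr}|x-y|$, and $|x-y|D$ is $e^{Cr}$-Lipschitz. The constant $C$ is absolute if the charts are standard and $\omega^*(p_i),|\kappa_i|\le m_i$.*

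*(b) There is a symmetric tensor $h\in L^\infty_{\rm loc}$ with $D*\rho=D_{h*\rho}$ for every mollifier $\rho$.*

*(c) The distribution $\mu=\mathcal R'(h)$ satisfies $\mu\ge\bar\kappa\,{\rm Id}$. It does not depend on the distance charts.*

*Proof.* Fix $r\ge1$ and write $m=m_i$. All constants in $O(\cdot)$ below are at most $e^{Cr}$.

*Step 1: $u_i$ has distortion $O(m)$ on $B(p_i,r)$.* Lift the lattice $\frac1{100}\mathbb Z^3\cap[-3r,3r]^3$ to $Y_i$. The unit ball about each lifted point has an $O(m)$-isometry to a Euclidean ball. For neighbouring points these maps differ by a Euclidean motion, up to $O(m)$. The product of the motions around a lattice square is ${\rm id}+O(m)$.

Normalize the maps along a comb-shaped spanning tree. Each remaining edge closes a loop bounding at most $Cr^2$ squares, so all neighbouring maps now agree up to $O(m)$. They define one map that changes short distances by $O(m)$, has $O(m)$-dense image, and converges to a Euclidean motion. Subdividing geodesics in the source and target shows that its distortion is $O(m)$. By (3.1), it agrees with $u_i$ up to a motion and an error $O(m)$.

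*Step 2: small scales.* For $x\in B(p_i,r)$, angles between directions to points at a definite distance converge to the Euclidean angles. These directions define an $o(1)$-isometry $I_x:\Sigma_x\to S^2$. Each such point has an almost opposite point, so the strainer estimate [BGP, §§5, 9] gives
$$u_i(y)-u_i(x)=d(x,y)\big(I_x(\uparrow_x^y)+o(1)\big)$$
uniformly for $x,y\in B(p_i,r)$, where $\uparrow_x^y$ is a direction to $y$. Thus $u_i$ is injective on this ball. Strained points are manifold points, so $u_i$ is also open. This proves the first assertion, and we identify points with their images. The displayed formula and the first variation formula also give:
$$d(x,y)-|x-y|\ \text{ is }o(1)\text{-Lipschitz in each variable on }B_r.\tag{3.2}$$

*Step 3: compactness.* Let $z$ lie on a geodesic with endpoints in $B_{r+1}$. Let $\bar z$ divide the Euclidean segment with the same endpoints in the same ratio. Triangle comparison and Step 1 give $|b-z|^2\ge|b-\bar z|^2-O(m)$ for all $b\in B_{r+3}$. Taking $b=z+(z-\bar z)/|z-\bar z|$ yields
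$$|z-\bar z|=O(m).\tag{3.3}$$

Given $x\ne y$ in $B_r$, extend the Euclidean segment $[x,y]$ by length $1$ at both ends, to $[x^-,y^+]$. Let $\gamma$ be a unit-speed geodesic of $Y_i$ from $x^-$ to $y^+$. By (3.3) it contains points $x'=x+O(m)$ and $y'=y+O(m)$. For each $b$, the function $d^2(b,\gamma(t))-t^2$ has second derivative at most $O(m)$. By (3.3) it is within $O(m)$ of an affine function. Their difference is therefore $O(m)$-Lipschitz between $x'$ and $y'$.

Put $F_i=(d^2-|x-y|^2)/m$. By (3.1), the function $\alpha(y)=(d^2(y,a_i^j)-|y-\bar a_i^j|^2)/m$ does not depend on $j$. Write $b=\sum c_j\bar a_i^j$ with $\sum c_j=1$. Then
$$\psi:=d^2(b,\cdot)-\sum c_jd^2(a_i^j,\cdot)={\rm const}+m\big(F_i(b,\cdot)-\alpha\big).$$
This function is within $O(m)$ of a constant. By the preceding paragraph it is $O(m)$-Lipschitz along $\gamma$ between $x'$ and $y'$. By (3.2) it is also $o(1)$-Lipschitz everywhere. Hence
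$$|\psi(x)-\psi(y)|\le O(m)|x-y|+o(m).$$
The symmetric function $F_i(b,y)-\alpha(b)-\alpha(y)$ is therefore $O(1)$-Lipschitz in both variables, up to an additive $o(1)$. Its restriction to the diagonal is $-2\alpha$, so the same holds for $\alpha$ and for $F_i$. Thus $F_i$ subconverges to an $e^{Cr}$-Lipschitz function $F$.

To control $D_i$ near the diagonal, note that
$$D_i(x,y)\ge D_i(x^-,y)-D_i(x^-,x),\qquad D_i(x',y')\le|D_i(x^-,y')-D_i(x^-,x')|.$$
By (3.2), $D_i(x,y)=D_i(x',y')+o(1)$. So $|D_i(x,y)|\le O(1)|x-y|+o(1)$. This proves convergence to $D=F/(2|x-y|)$, and (a).

*Step 4: the limit.* For $z\in[x,y]$, the triangle inequality in $Y_i$ gives $D(x,y)\le D(x,z)+D(z,y)$. The Euclidean triangle inequality, applied to points on $Y_i$-geodesics, gives the reverse inequality. So $D$ is additive along lines. By (a),
$$(D*\rho)(x,x+te)=\tfrac12\int_0^tH(x+\tau e,e)\,d\tau$$
for unit vectors $e$, where $H(x,e)$ is smooth in $x$, uniformly in $e$. It is continuous in $e$, being a locally uniform limit of difference quotients. Extend $H$ to be 2-homogeneous in $e$.

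In curvature $\ge\kappa_i$, any points $p,x_j$ and weights $c_j\ge0$ satisfy [St]
$$\sum_{j,l} c_jc_l\,d(p,x_j)\,d(p,x_l)\cos\tilde\angle_{\kappa_i}x_jpx_l\ge0.$$
Take $x_j=p+v_j$ with $\sum c_j=1$ and $\sum c_jv_j=0$. The Euclidean term vanishes. Dividing by $m$ and expanding the cosine law gives
$$2\sum_j c_jF(p,x_j)-\sum_{j,l} c_jc_lF(x_j,x_l)\ge\frac{\bar\kappa}3\sum_{j,l} c_jc_l|v_j\wedge v_l|^2.\tag{3.4}$$
This inequality is linear and translation invariant, so it also holds for $F*\rho$.

Use the four vectors $\pm tV,\pm tW$ with equal weights. At order $t^2$ we get, at $p$,
$$H(V+W)+H(V-W)\le2H(V)+2H(W).$$
Replacing $(V,W)$ by $(V+W,V-W)$ reverses this inequality. So $H$ is a quadratic form. Letting $\rho$ concentrate and using (a) gives (b).

Put $k=h*\rho$. For the metric $\delta+\varepsilon k$, the vectors $V_j=\exp_p^{-1}x_j$ satisfy $|\sum c_jV_j|^2=O(\varepsilon^2)$ and
$$d^2(x_j,x_l)=|V_j-V_l|^2-\tfrac13\langle\mathcal R(V_j\wedge V_l),V_j\wedge V_l\rangle+O(\varepsilon t^5),$$
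with constants now depending on $k$. Differentiating in $\varepsilon$, the left side of (3.4) for $F*\rho$ equals
$$\tfrac13\sum c_jc_l\langle\mathcal R'(k)(v_j\wedge v_l),v_j\wedge v_l\rangle+O(t^5).$$
Hence $\mu*\rho\ge\bar\kappa\,{\rm Id}$.

Finally, by (3.1) and the convergence of $F_i$, any other distance chart has the form ${\rm id}+m\zeta_i$ up to a motion, with $\zeta_i$ subconverging locally uniformly to some $\zeta$. This changes $h$ by $-\mathcal L_\zeta\delta$ and leaves $\mu$ unchanged. ∎

**Linear smoothing.** Let $\mathcal K$ be the set of functions $D$ satisfying (a), with the absolute constant, and (b). It is compact under locally uniform convergence. For any $D$ satisfying (a) and (b), the tensor $h$ grows at most exponentially. Put
$$h_t=e^{t\Delta}h,\qquad W_t=\operatorname{div}h_t-\tfrac12\nabla\operatorname{tr}h_t,\qquad \xi=\int_0^1W_t\,dt.$$
Locally $|W_t|\le Ct^{-1/2}$, so $\xi$ is continuous. Moreover $(h_1,\xi)\in C^\infty_{\rm loc}\times C^0_{\rm loc}$ depends continuously on $D\in\mathcal K$. Since $\partial_th_t=-2{\rm Ric}'(h_t)+\mathcal L_{W_t}\delta$, we have
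$$E:=\lim_{\tau\to0}\int_\tau^12D_{{\rm Ric}'(h_t)}\,dt=D-D_{h_1}+D_\xi.\tag{3.5}$$
Thus $E$ is continuous. It depends only on $\mu$, because $\mathcal R'(h_t)=e^{t\Delta}\mu$.

## 4. Linearizing the model flows

**Proposition 4.1.** *Suppose the initial spaces of model flows $(N_i,g_i(t))$ form an almost flat sequence, with limit data $\mu$ and $E$. In normal coordinates of $g_i(1)$ at $p_i$, we have $g_i(1)-\delta=O(m_i)$ in $C^\infty_{\rm loc}$. Moreover, locally uniformly,*
$$\mathcal R(g_i(1))/m_i\to e^\Delta\mu,\qquad (d_0-d_1)/m_i\to E.$$

*Proof.* Put $S^*(x)=\max_ye^{-2d_0(x,y)}S(y,1)$. We first assume that $S^*(p_i)=O(m_i)$.

*Positive times.* The flows converge to flat $\mathbb R^3$, by Lemma 2.2. On bounded sets $S(\cdot,t)\le Cm_i/t$ for $t\le1$, since $tS$ is nondecreasing. Interior estimates for the curvature equation then give $(g_i(t)-\delta)/m_i\to k(t)$ smoothly on $\mathbb R^3\times(0,1]$, where $\partial_tk=-2{\rm Ric}'(k)$. The tensor $\mathcal R'(k(t))$ is a nonnegative solution of the heat equation. By Widder's theorem it equals $e^{t\Delta}\tilde\mu$ for a measure $\tilde\mu\ge0$. Define $\tilde E\in[0,\infty]$ from $\tilde\mu$ by the integral in (3.5).

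*Small times.* Let $y$ range over a bounded set and let $t\le\frac12$. Join $(p_i,1)$ to $(y,\frac12)$ and then stay at $y$. This path shows that the reduced distance to $(y,t)$ is at most $C+Cm_i|\log t|$. By [Pe, Corollary 9.5], the heat kernel satisfies $K(p_i,1;y,t)\ge c\sqrt t$ for large $i$. Since $S$ is a nonnegative supersolution of the heat equation,
$$\int_{B_r}S\,dv_t\le C_rm_it^{-1/2}.$$
Now $-\partial_td_t$ is the integral of the Ricci curvature along a geodesic, and $dv_1\le dv_t$. The segment inequality [CC], applied at each time, gives
$$\iint_{B_r\times B_r}(d_0-d_\tau)\,dv_1\,dv_1\le C_rm_i\sqrt\tau.$$
It follows that $(d_0-|x-y|)/m_i\to D_{k(1)}+\tilde E$ in $L^1_{\rm loc}$.

*Identifying the limit.* By Fubini's theorem we can choose affinely independent points $a^j$ such that this convergence holds at the pairs $(a^j,a^l)$, and holds for $(a^j,\cdot)$ both almost everywhere and in $L^1_{\rm loc}$. The distance chart with $\bar a^j=a^j$ is then $u_i={\rm id}+m_i\zeta_i$, where $\zeta_i\to\zeta$ almost everywhere and in $L^1_{\rm loc}$. Proposition 3.1 gives
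$$D_{k(1)}+\tilde E=D+D_\zeta\quad\text{a.e.}$$
Mollifying, we get $\lim_{t\to0}k(t)*\rho=h*\rho+\mathcal L_{\zeta*\rho}\delta$. Applying $\mathcal R'$ shows that $\tilde\mu=\mu$. So $\tilde E=E$ is continuous, and by (3.1) so is $\zeta$.

It remains to show that $\zeta_i\to\zeta$ locally uniformly. Let $x_i\to x$ and $w_i=\zeta_i(x_i)-\zeta(x)$, with $w_i/|w_i|\to e$. Choose $y\ne x$ near $x$ such that $\zeta_i(y)\to\zeta(y)$ and $y-x$ makes an angle less than $\pi/4$ with $e$. The inequality $d_1\le d_0$ gives
$$|y-x_i|\le|u_i(y)-u_i(x_i)|+m_i\big(C|x-y|+o(1)\big).$$
Also $y-x_i=u_i(y)-u_i(x_i)+m_i(\zeta_i(x_i)-\zeta_i(y))$. Project this identity onto the direction of $u_i(y)-u_i(x_i)$. We obtain
$$\tfrac12\limsup|w_i|\le C|x-y|+|\zeta(x)-\zeta(y)|.$$
Let $y\to x$. This proves the proposition under our extra assumption.

*Removing the assumption.* We claim that $S^*\le C\omega^*$ on all model flows. Otherwise there are points $x_i$ with $S^*(x_i)>i\,\omega^*(x_i)$. Let $y_i$ attain the maximum defining $S^*(x_i)$. Then
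$$m_i':=S(y_i,1)=S^*(y_i)>i\,\omega^*(y_i).$$
So $\omega^*(y_i)\to0$. The initial spaces converge to a flat manifold with Euclidean volume growth, that is, to $\mathbb R^3$. Hence $m_i'\to0$. The case already proved applies at $y_i$ with normalization $m_i'$, and $\mu=0$ by Step 1 of Proposition 3.1. This contradicts $S(y_i,1)/m_i'=1$. ∎

## 5. Smoothing with small relative error

Fix $s_i\to0$. On $X_i=s_i^{-1}X$ put
$$m(p)=s_i^2+\omega^*(p).$$
This function is bounded, and $\log m$ is 2-Lipschitz. If $m(p_i)\to0$, then $(X_i,p_i,m(p_i))$ is an almost flat sequence.

### Local models

Enumerate the $G$-orbits of vertices. Choose, once and for all and $G$-equivariantly, a model flow from the tangent cone at each vertex. By Lemma 2.1, if $\varepsilon_i\to0$ slowly enough, every ball $B(p,1/\varepsilon_i)\subset X_i$ has an $\varepsilon_i$-isometry $f$ to a ball in the initial space of a model flow.

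We can also require the following. If $p$ is within $1/\varepsilon_i$ of a vertex $x$ in one of the first $1/\varepsilon_i$ orbits, then $x$ is unique, the flow is the chosen one, and $f$ is a logarithm map at $x$.

A *local model* $(N_p,g_p,f_p)$ at $p$ is defined as follows.

* If $m(p)\ge\sqrt{\varepsilon_i}$, it is $(N,g(1),f)$ for a flow and a map as above.
* If $m(p)<\sqrt{\varepsilon_i}$, Proposition 3.1 gives a standard chart $u$ and $D\in\mathcal K$ with
$$d(x,y)=|ux-uy|+m(p)\big(D(ux,uy)+o(1)\big).$$
This holds uniformly in $p$, on balls whose radii tend to infinity. Take $g_p=\delta+m(p)h_1$ on a large Euclidean ball, and $f_p=u-m(p)\,\xi\circ u$.

The group $G$ carries local models to local models. Write $d_p(x,y)=d_{g_p}(f_px,f_py)$.

**Lemma 5.1.** *Let $p_i,q_i\in X_i$ be at bounded distance, let $m_i=m(p_i)$, and choose any local models at these points. Subsequentially, on bounded sets:*

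*(a) $(N_{p_i},g_{p_i})$ converges smoothly to the time-one slice of a model flow with initial space $\lim(X_i,p_i)$. The maps $f_{p_i}$ converge to the identity and have $o(m_i)$-dense image.*

*(b) $d_{p_i}-d_{q_i}=o(m_i)$.*

*(c) If $m_i\to0$, then $\mathcal R(g_{p_i})/m_i\to e^\Delta\mu$. In suitable coordinates both metrics are $\delta+O(m_i)$ in $C^\infty_{\rm loc}$, and $f_{p_i}-f_{q_i}=O(m_i)$.*

*Proof.* Part (a) follows from the definitions, compactness of model flows, and equicontinuity of the fields $\xi$.

If $m_i$ stays away from $0$, both local models come from flows. If the blow-up contains a line, (b) follows from Lemma 2.2. Otherwise both models eventually use the same vertex flow, and their logarithm maps differ by $o(1)$.

If $m_i\to0$, both kinds of local model satisfy
$$d_{p_i}=d-m_iE+o(m_i),\qquad \mathcal R(g_{p_i})=m_ie^\Delta\mu+o(m_i).$$
For the second kind this follows from (3.5). For the first kind $\varepsilon_i=o(m_i)$, so the initial spaces form an almost flat sequence with the same limit $D$ as $X_i$, and Proposition 4.1 applies. The same formulas hold at $q_i$, since $\mu$ and $E$ do not depend on the chart. Finally, both maps have distortion $O(m_i)$, so they agree up to a motion and an error $O(m_i)$. ∎

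### Gluing

**Proposition 5.2.** *There are closed connected Riemannian 3-manifolds $(M_i,g_i)$ with isometric $G$-actions, and equivariant maps $\Psi_i:X_i\to M_i$ with $o(1)$-dense image, with the following properties. For any $p_i\in X_i$, subsequentially:*

*(a) $(M_i,g_i,\Psi_ip_i)$ converges smoothly to the time-one slice of a model flow with initial space $\lim(X_i,p_i)$. The maps $\Psi_i$ converge to the identity, and preimages of bounded sets are uniformly bounded.*

*(b) If $m(p_i)\to0$, then $\mathcal R(g_i)/m(p_i)\to e^\Delta\mu$ locally uniformly.*

*Proof.* We use Gromov's embedding by distance functions, and average normal projections as in [FMN]. We omit the index $i$. All estimates are uniform, by Lemma 5.1.

Fix $\sigma<1/100$ so small that balls of radius $100\sigma$ in the local models are nearly Euclidean and lie within the injectivity radius. Let $\chi$ be smooth, equal to $1$ on $[0,\sigma]$ and to $0$ on $[3\sigma,\infty)$, with $\chi'<0$ in between.

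Choose a maximal $\sigma/100$-separated set $Z\subset X_i$ and a local model at each of its points. Translating by $G$ gives points $z_a$ and models $(N_a,g_a,f_a)$, indexed by $a\in\mathcal A=G\times Z$. On $B_a=B(f_az_a,20\sigma)$ and on $X_i$, respectively, define maps to $\mathbb R^{\mathcal A}$ by
$$\Phi_a(y)=\big(\chi(d_{g_a}(y,f_az_b))\big)_{b},\qquad \Phi(x)=\big(\chi(d_b(x,z_b))\big)_b .$$
An entry is set to zero if $z_b$ is farther than $C_0+1$ from $z_a$, respectively from $x$. This is consistent with (2.1). Only boundedly many entries are nonzero.

The points $f_az_b$ are $\sigma/50$-dense. So the $\Phi_a$ are uniformly bi-Lipschitz embeddings with all derivatives bounded. Away from $\partial B_a$, their images have tubular neighbourhoods of uniform size. By Lemma 5.1(b),
$$\Phi_a\circ f_a=\Phi+o(m).\tag{5.1}$$

Let $U$ be a neighbourhood of $\Phi(X_i)$ of small fixed radius, and put $U_a=\{w\in U:w_a>1/4\}$. Let ${\rm pr}_a:U_a\to B_a$ be nearest-point projection to $\Phi_a(B_a)$ followed by $\Phi_a^{-1}$. Let $\Pi_a(w)$ be the orthogonal projection onto the normal space at that nearest point. We claim that on overlaps
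$$\Phi_a{\rm pr}_a-\Phi_b{\rm pr}_b,\qquad \Pi_a-\Pi_b,\qquad {\rm pr}_a^*g_a-{\rm pr}_b^*g_b\tag{5.2}$$
are $o(m)$ in every $C^k$ norm.

Put $\phi={\rm pr}_b\Phi_a$. It suffices to prove this estimate for $\Phi_b\phi-\Phi_a$ and $\phi^*g_b-g_a$. Both are $O(m)$ in every $C^k$ norm. This is trivial if $m$ stays away from $0$, and otherwise follows from Lemma 5.1(c). After division by $m$ they therefore subconverge smoothly. The first limit vanishes, by (5.1) and the $o(m)$-density of the image of $f_a$. Also $\phi f_a=f_b+o(m)$, so $\phi$ changes distances by $o(m)$. Hence the second limit vanishes too. This proves the claim.

Put $\varphi_a(w)=\beta(w_a)/\sum_b\beta(w_b)$, where $\beta\ge0$ is smooth and positive exactly on $(\frac12,\infty)$. This is an invariant partition of unity on $U$ with bounded derivatives. Let $\Pi$ be the spectral projection of $\sum\varphi_a\Pi_a$ for its eigenvalues near $1$. Define
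$$M_i=\Big\{w\in U:\ \Pi(w)\Big(w-\sum_a\varphi_a(w)\,\Phi_a{\rm pr}_a(w)\Big)=0\Big\},\qquad g_i=\sum_a\varphi_a\,{\rm pr}_a^*g_a .$$
On $U_a$ we may apply $\Pi_a$ to the defining equation without changing its solutions. By the claim, the result is an $o(m)$ perturbation of the equation $w-\Phi_a{\rm pr}_a(w)=0$. By the implicit function theorem, $M_i$ is locally a normal graph over $\Phi_a(B_a)$, of size $o(m)$ in every $C^k$ norm. It lies within $o(1)$ of $\Phi(X_i)$, so it is a closed manifold. In these charts $g_i=g_a+o(m)$ in every $C^k$ norm.

Let $\Psi_i(x)$ be the point of $M_i$ nearest to $\Phi(x)$. The correspondence $f_{p_i}(x)\leftrightarrow\Psi_i(x)$ preserves, up to $o(1)$ and in both directions, all distances below a fixed small constant. Subdividing paths shows that $M_i$ is connected, that preimages of bounded sets are bounded, and that the correspondence converges to an isometry. Now apply Lemma 5.1. ∎

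On $M_i$ define
$$\mathcal M(x)=\max_ye^{-d(x,y)}\int_{B(y,1)}|\mathcal R|\,dv.$$

**Corollary 5.3.** *There are $\theta_i\to0$ such that $\lambda_1(g_i)\ge\kappa s_i^2-\theta_i(\mathcal M+s_i^2)$.*

*Proof.* By Propositions 5.2 and 3.1(c), $\lambda_1\ge\kappa s_i^2-o(m(p))$ near $\Psi_i(p)$, uniformly in $p$. So it suffices to prove $\omega^*(p)\le C(\mathcal M(\Psi_ip)+s_i^2)$ for large $i$.

Let $q$ attain the maximum defining $\omega^*(p)$. Then $\omega^*(q)=\omega(q)$. Also $d(\Psi_ip,\Psi_iq)\le2d(p,q)+1$, by Proposition 5.2(a) and subdivision. Thus it suffices to show that, at points where $\omega^*=\omega$,
$$\omega(q)\le C\Big(s_i^2+\int_{B(\Psi_iq,1)}|\mathcal R|\,dv\Big).$$
Suppose that the ratio of the two sides tends to infinity at points $q_i$. Then $\omega(q_i)/m(q_i)\to1$.

If $m(q_i)$ stays away from $0$, the limiting model flow has a flat ball at time $1$. By the strong maximum principle it is flat. So $\omega(q_i)\to0$, a contradiction.

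If $m(q_i)\to0$, then $\bar\kappa=0$, so $\mu\ge0$. As $e^\Delta\mu$ vanishes on a ball, $\mu=0$. By Saint-Venant's theorem, $h*\rho=\mathcal L_\zeta\delta$ for a smooth field $\zeta$. The chart $u_i+m(q_i)\,\zeta\circ u_i$ then shows that
$$\limsup\frac{\omega(q_i)}{m(q_i)}\le C\sup_{B_2\times B_2}|D-D*\rho|.$$
The right side can be made arbitrarily small, again a contradiction. ∎

## 6. Nonlocal pinching under Ricci flow

Consider a Ricci flow on a closed 3-manifold, defined for $t\in[t_0,T]$ with $t_0>0$, such that
$$|\mathcal R|\le A/t,\qquad \operatorname{vol}B_t(x,\sqrt t)\ge vt^{3/2}.\tag{6.1}$$
Put $t_k=4^kt_0$. Using the metric at time $t_k$, define
$$a_k(y)=t_k^{-3/2}\int_{B(y,\sqrt{t_k})}|\mathcal R|\,dv,\qquad \mathcal M_k(x)=\max_ye^{-d(x,y)/\sqrt{t_k}}a_k(y).$$

**Proposition 6.1.** *There are $\theta_*,T_*,C>0$, depending only on $A$ and $v$, with the following property. Suppose $T\le T_*$ and $-\lambda_1\le b+\theta\mathcal M_0$ at time $t_0$, where $b\le2$ and $0\le\theta\le\theta_*$. Put $\beta=\max(b,0)$. Then on $[t_0,T]$*
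$$-\lambda_1\le b+C(\theta+\beta t)(|S|+1)+C\theta t_0^{1/2}t^{-3/2},\qquad S\ge-6\beta-C\theta t_0^{1/2}t^{-3/2}.$$

*Proof.* *Algebra.* For $0\le\eta\le1$, put $w=-\lambda_1-\eta S$. Since $S\ge3\lambda_1$,
$$S\ge-3w_+,\qquad |\mathcal R|\le C(S+4w_+).\tag{6.2}$$
For constant $\eta$, Hamilton's equation [H1] gives $(\partial_t-\Delta)w\le-2Q_\eta$ in the barrier sense, where
$$Q_\eta=\lambda_1^2+\lambda_2\lambda_3+\eta\Big(\sum_j\lambda_j^2+\sum_{j<l}\lambda_j\lambda_l\Big).$$
We have $Q_\eta\ge0$ whenever $w\le0$; compare [CXZ]. This is clear if $\lambda_1\ge0$. Otherwise normalize $S=1$ and write $\lambda_1=-e$, where $0<e\le\eta$. Then $\lambda_2\lambda_3\ge-e(1+2e)$, and
$$Q_\eta\ge Q_e=e+2e^2+e^3+(1-e)\lambda_2\lambda_3\ge e^2+3e^3.$$
In general, adding $w_+/(1+3\eta)$ to each eigenvalue shows that $-2Q_\eta\le Cw_+|\mathcal R|$.

Now let $\eta$ depend on time, and put $f=w-b(t)$, where $b(t)\le2\beta$. By (6.2), for an absolute constant $C_1$,
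$$(\partial_t-\Delta)f\le Cf_+|\mathcal R|+C_1\beta(S+4f_++8\beta)-\eta'S-b'.$$
With the choices $\eta'=C_1\beta$ and $b'=8C_1\beta^2$, we obtain
$$(\partial_t-\Delta)f_+\le Cf_+/t.\tag{6.3}$$

*Induction.* Put $\theta_k=2^{-k}\theta$. We construct functions $\eta(t)$ and $b(t)$, starting from $0$ and $b$, such that
$$f\le\theta_k\mathcal M_k\quad\text{at time }t_k.\tag{6.4}$$
Between the times $t_k$ they have the derivatives just chosen. At $t_{k+1}$ they jump by $C\theta_k$ and $C\theta_k\beta$, respectively. Thus
$$\eta(t)\le C(\theta+\beta t),\qquad b(t)\le b+C\beta(\theta+t).$$
In particular $\eta\le1$ and $b(t)\le2\beta$ if $\theta_*$ and $T_*$ are small.

Assume (6.4). By (6.1), the geometry on $[t_k,t_{k+1}]$ is bounded at scale $\sqrt{t_k}$, so the heat kernel has the usual Gaussian bounds. Also $\log\mathcal M_k$ is $t_k^{-1/2}$-Lipschitz. Hence (6.3) gives
$$f\le C\theta_k\mathcal M_k\quad\text{on }[t_k,t_{k+1}]\cap[t_0,T],\text{ before the jump.}\tag{6.5}$$
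Suppose $t_{k+1}\le T$. For small $\theta_*$ and $T_*$, (6.5) implies ${\rm Ric}\ge-1/(10t)$. Therefore $d_{t_{k+1}}\le\frac32d_{t_k}$.

The function $S$ is a supersolution of the heat equation. By (6.2) and (6.4), whenever $d_{t_k}(x,y)\le L\sqrt{t_k}$,
$$S(x,t_{k+1})+8\beta+C\theta_k\mathcal M_k(x)\ge c_La_k(y)\ge0.\tag{6.6}$$
Here $c_L>0$, and $C$ does not depend on $L$.

Given $x$, let $y$ attain the maximum defining $\mathcal M_k(x)$. Then $\mathcal M_k(y)=a_k(y)\ge\mathcal M_k(x)$. If $d_{t_k}(x,y)\le L\sqrt{t_k}$, we use (6.6) directly.

Otherwise, apply (6.6), with a fixed constant in place of $L$, at the points of $B_{t_{k+1}}(y,\sqrt{t_{k+1}})$. On this ball $\mathcal M_k\le Ca_k(y)$, so for small $\theta_*$ we get $a_k(y)\le C(a_{k+1}(y)+\beta)$. Since $d_{t_{k+1}}/\sqrt{t_{k+1}}\le\frac34d_{t_k}/\sqrt{t_k}$, it follows that
$$\mathcal M_k(x)\le Ce^{-L/4}\mathcal M_{k+1}(x)+C\beta.$$

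The left side of (6.6) is always nonnegative. So in both cases
$$\mathcal M_k\le c_L^{-1}\big(S(\cdot,t_{k+1})+8\beta+C\theta_k\mathcal M_k\big)+Ce^{-L/4}\mathcal M_{k+1}+C\beta.$$
Choose $L$ large, and then $\theta_*$ small enough to absorb the term in $\mathcal M_k$ on the right. Substituting in (6.5) gives, at time $t_{k+1}$,
$$f\le C\theta_kS+C\theta_k\beta+\tfrac12\theta_k\mathcal M_{k+1}.$$
The jumps of $\eta$ and $b$ remove the first two terms. This completes the induction.

Finally, $\theta_k\mathcal M_k\le C\theta t_0^{1/2}t^{-3/2}$ on $[t_k,t_{k+1}]$. Both conclusions now follow from (6.5) and (6.2). ∎

## 7. Proof of Theorem B

We need a version of N. Li's Lipschitz–volume rigidity [Li] that allows noncompact spaces.

**Lemma 7.1.** *Let $\pi:Y'\to Y$ be a proper 1-Lipschitz surjection between Alexandrov 3-spaces, with $\pi_*\mathcal H^3\le\mathcal H^3$. If $Y'$ has no boundary, then $\pi$ is an isometry.*

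*Proof.* The singular set of $Y'$ has Hausdorff dimension at most $1$ [BGP, §10]. So does its image $Z$. Let $y\notin Z$. Its preimages have volume density $1$, and their densities sum to at most the density of $y$. Hence $y$ is regular and has a single preimage $x$.

If $\pi(x_j)=y_j\to y$, then $x_j\to x$ by properness. Put $r_j=d(x,x_j)/2$. The disjoint balls $B(x,r_j)$ and $B(x_j,r_j)$ have asymptotically Euclidean volume, and they map into $B(y,r_j)\cup B(y_j,r_j)$. Comparing volumes in $T_yY=\mathbb R^3$ gives $d(y,y_j)\ge(2-o(1))r_j$. So $\pi^{-1}$ has pointwise Lipschitz constant at most $1$ off $Z$. It is therefore 1-Lipschitz along every geodesic that avoids $Z$.

Fix $y\notin Z$. By angle comparison, the endpoint of a minimizing geodesic from $y$ through $z\in Z$ depends in a locally Lipschitz way on $z$ and on the length. Such endpoints form a set of dimension at most $2$. Hence $d(x,x')\le d(\pi x,\pi x')$ for almost every pair $(x,x')$, and by continuity for every pair. ∎

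Let $\pi_i:M_i\to X_i$ be a Borel map with $\Psi_i\pi_i$ within $o(1)$ of the identity. By Proposition 5.2(a) and (2.1), for each fixed $L$ and large $i$, $\pi_i$ increases distances of size at most $L$ by at most $C_0+1$. Subdividing geodesics and letting $L\to\infty$ gives
$$d(\pi_ix,\pi_iy)\le(1+o(1))\,d_{g_i}(x,y)+C.\tag{7.1}$$

Next let $r_i\to\infty$. Let $\varphi_i:X_i\to[0,1]$ be $O(1/r_i)$-Lipschitz and supported in a ball of radius $O(r_i)$. Then
$$\int\varphi_i\circ\pi_i\,dv_{g_i}\le\int\varphi_i\,d\mathcal H^3+o(r_i^3).\tag{7.2}$$
To see this, split $\varphi_i$ by a partition of unity at a fixed scale $L$. On a model flow $dv_1\le\mathcal H^3_{d_0}$, and in the limit $\pi_i$ moves points by at most $C_0$. So each of the $O(r_i^3/L^3)$ pieces contributes an error $O(L^2)$. Now let $L\to\infty$.

Start the Ricci flow $g_i(t)$ at time $s_i^2$ from the metric $s_i^2g_i$. It is $G$-invariant. Put $A=2A_0$, and let $T_i\le T_*$ be maximal such that (6.1) holds on $[s_i^2,T_i]$. Model flows satisfy (6.1) with a factor $2$ to spare. So Proposition 5.2(a), Hamilton's compactness theorem and uniqueness give $T_i/s_i^2\to\infty$. By Corollary 5.3, Proposition 6.1 applies with $\theta=\theta_i$ and $b=\theta_i-\kappa$.

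**Claim.** *Let $\tau_i\le T_i$ with $\tau_i/s_i^2\to\infty$, and let $y_i\in M_i$. The flows $(M_i,\tau_i^{-1}g_i(\tau_it),y_i)$ subconverge to a complete flow $(N,g(t))_{0<t\le1}$ whose initial space is $Y=\lim(\tau_i^{-1/2}X,\pi_iy_i)$.*

*Proof.* The limit flow exists by (6.1). By Proposition 6.1 its sectional curvature is bounded below. Hence $d_0=\lim_{t\to0} d_t$ exists and satisfies $d_0-C\sqrt t\le d_t\le e^{Ct}d_0$. The Alexandrov space $(N,d_0)$ is homeomorphic to $N$, so it has no boundary.

In the rescaled metrics, (7.1) and the bound $|\mathcal R|\le A/t$ give
$$d(\pi_ix,\pi_iy)\le(1+o(1))\,d_t(x,y)+C\sqrt t.$$
So $\pi_i$ converges to a 1-Lipschitz map $\pi:(N,d_0)\to Y$.

The lower bound for $S$ in Proposition 6.1 is integrable in time. It shows that volume elements grow by a factor at most $e^{C\theta_i+Ct}$. With (7.2) this gives $\pi_*dv_t\le e^{Ct}\mathcal H^3$. Letting $t\to0$ and using volume convergence, we get $\pi_*\mathcal H^3\le\mathcal H^3$.

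Suppose $d(\pi_iy,\pi_iy_i)\le r$. Lifting a geodesic by $\Psi_i$, join $y$ to $y_i$ by a path whose $\pi_i$-image stays in $B(\pi_iy_i,r+1)$. At time $1$, the unit balls centred on this path have volume at least $v$ and map into $B(\pi_iy_i,r+C)$. The preimage of that ball has volume at most $C(r)$. Hence $d_1(y,y_i)\le C'(r)$. So $\pi$ is proper and onto, and Lemma 7.1 applies. ∎

Suppose $T_i\to0$. Apply the claim with $\tau_i=T_i$, at points where one inequality in (6.1) is an equality at time $T_i$. By Proposition 6.1 the limit has $\sec\ge0$. Its time slices have the same asymptotic cone as the blow-up $Y$, so their $r$-balls have volume at least $4vr^3$. The limit is therefore part of a model flow. This contradicts the equality.

Thus $T_i\ge T>0$. The claim with $\tau_i=T$ gives a flow with initial space $X$. The $G$-actions pass to the limit, and $\pi$ is equivariant. Letting $\theta_i\to0$ in Proposition 6.1 gives the stated curvature bound. ∎

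## 8. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** For $\kappa\ge0$ this is contained in Theorem B. Let $\kappa<0$. Then $\sec g(t)\ge\kappa-\Lambda$ for some constant $\Lambda>0$. Fix $\varepsilon>0$. We perturb $g(t)$ near
$$Z_t=\{\lambda_1(g(t))\le\kappa-\varepsilon\}.$$

Put $\hat g=g(t)/t$. On $Z_t$, Theorem B gives $S(\hat g)\ge c(\varepsilon)>0$ for small $t$, while $\lambda_1(\hat g)\to0$. So pointed limits of $\hat g$ at points of $Z_t$, as $t\to0$, belong to the compact family $\mathcal F$ of time-one slices $(N,z)$ of model flows with $\lambda_1(z)=0$ and $S(z)\ge c(\varepsilon)$.

By the strong maximum principle [H1], each member of $\mathcal F$ is $\mathbb R\times P$, with $P$ a positively curved plane. Let $\zeta$ be the $\mathbb R$-coordinate, with $\zeta(z)=0$. Call a tangent plane *vertical* if it contains $\partial_\zeta$. These are exactly the planes of zero curvature.

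The total curvature of $P$ is at most $2\pi$, and $|\nabla S|$ is bounded. Hence any slab $\{|\zeta-\zeta_0|\le4\}$ contains at most $n=n(\varepsilon)$ points that are 1-separated and have $S\ge c(\varepsilon)$. Put $\varepsilon'=\varepsilon/(2n|G|)$.

By Greene–Wu [GW], $P$ has a smooth, Lipschitz, strictly convex exhaustion function $u$. Let $\psi=\phi(u)$, where $\phi$ is convex, nonincreasing and eventually zero. Choose $\phi$ linear and steep on $u(B(z,2))$, with $\phi''$ small everywhere. Then $\psi$ has compact support, and
$$\nabla^2\psi\le\varepsilon'\ \text{ on }P,\qquad \nabla^2\psi\le-2\Lambda\ \text{ on }B(z,2).$$
Let $k=2\chi(\zeta)\psi\,d\zeta^2$, where $0\le\chi\le1$, $\chi=1$ on $[-2,2]$, and $\chi$ is supported in $[-3,3]$. In a metric $g_P+f^2d\zeta^2$, the plane $\partial_\zeta\wedge e$ has curvature $-\nabla_P^2f(e,e)/f$, even when $f$ depends on $\zeta$. So the first variation of its curvature in the direction $k$ is $-\chi\nabla^2\psi(e,e)$.

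Choose a maximal 1-separated set $\{z_j\}\subset Z_t$ for $\hat g$. Transplant such a tensor to each $z_j$ from a nearby member of $\mathcal F$. The splitting varies continuously in $\mathcal F$, so by compactness finitely many members suffice to ensure the following. In every limit as $t\to0$, the tensor $k_j$ is supported in $\{|\zeta-\zeta(z_j)|\le4\}$. Its first variation on vertical planes is at least $-2\varepsilon'$ everywhere, and at least $\Lambda$ on $\bar B(z_j,1)$.

Let $k_t$ be the sum of all $G$-translates of the $k_j$. It is bounded in $C^3(\hat g)$. For $\tilde g_t=t(\hat g+tk_t)$ and any plane $\sigma$,
$$\sec_{\tilde g_t}(\sigma)=\sec_{g(t)}(\sigma)+\sec'_{\hat g}(k_t)(\sigma)+O(t),$$
where $\sec'$ denotes the first variation.

We claim that $\sec\tilde g_t\ge\kappa-3\varepsilon$ for small $t$. Otherwise take violating planes with $t\to0$. They lie over the support of $k_t$, and their $\hat g$-curvatures tend to $0$. So they converge to a vertical plane in a member of $\mathcal F$. At most $n|G|$ summands contribute there. The limiting first variation is thus at least $-\varepsilon$, and at least $\Lambda-\varepsilon$ if the base points lie in $Z_t$. In either case $\liminf\sec_{\tilde g_t}(\sigma)\ge\kappa-2\varepsilon$, a contradiction.

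The metric $\frac{\kappa-3\varepsilon}{\kappa}\tilde g_t$ therefore has $\sec\ge\kappa$. Since $\tilde g_t$ is $(1+O(t))$-bi-Lipschitz to $g(t)$, letting $t\to0$ and then $\varepsilon\to0$ proves the theorem. ∎

**Proof of Corollary C.** If $\partial X\ne\emptyset$, pass to the double. If the resulting space is not a manifold, pass to its ramified orientation double cover. Both operations preserve the curvature bound, and the result $\tilde X$ is a closed manifold [GG, HS]. The cover is canonical, so $X=\tilde X/G$ with $|G|\le4$. The quotients $X_j=(\tilde X,g_j)/G$ of the metrics from Theorem A prove part 1.

The space of directions at a point of $\partial X$ is a disk, so the cover is unramified there. The stabilizer of each point over $\partial X$ is thus generated by one reflection. Hence $\partial X_j$ is a smooth totally geodesic surface, and has curvature $\ge\kappa$. Under noncollapsing convergence, the boundary components converge in their intrinsic metrics [Pet, Theorem 1.2]. This proves part 2. ∎

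**Proof of Corollary D.** By the stability theorem, these spaces form an open subset of the complete space of compact Alexandrov spaces with curvature $\ge\kappa$ and dimension at most $3$. So they form a Baire space.

We now argue as in [IRV]. Volume density is lower semicontinuous under noncollapsing convergence. So the spaces having a point of density at most $1-1/n$ form a closed set. By Theorem A this set has empty interior. Outside the union of these sets, every point has density $1$, and hence a Euclidean tangent cone. ∎
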